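\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathrm U}
\newcommand{\dd}{\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}
\title{Stretched exponential convergence to tangent cones\\
of special Lagrangian 3-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A minimal submanifold approaches an integrable tangent cone with smooth link at a power rate. This paper asks whether that remains true for the simplest integrable cone with singular link, a pair of 3-planes meeting along a line. The answer is no, even for calibrated submanifolds of Euclidean space.

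We exhibit special Lagrangian 3-folds in $\C^3$ with an isolated singularity and such a tangent cone, whose rescaled distance from the cone at radius $r$ is $\exp\bigl(-(1+o(1))\sqrt{\log(1/r)}\,\bigr)$. Among Joyce's $\U(1)$-invariant graphs this is the only alternative to a power rate. We deduce that the singular set of a 3-dimensional area-minimizing current need not lie in finitely many $C^{1,\beta}$ arcs, even locally.
\end{abstract}

\section{Introduction}\label{s1}

In 1981, Allard and Almgren \cite{AlAl} proved that a minimal submanifold converges to a multiplicity one tangent cone at a \emph{power rate}, provided the link is smooth and \emph{integrable}, that is, its Jacobi fields come from families of minimal links. Without integrability the cone is still unique \cite{Sim1}, but the rate can be logarithmic \cite{AdSi}.

For singular links, the first case to test is a pair of 3-planes meeting along a line. The link is a pair of great spheres, and every Jacobi field on either sphere comes from a rotation. This leads to the following question.
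\medskip

\noindent{\bf The Rate Problem.} {\it Let $N$ be a $3$-dimensional area-minimizing integral current in Euclidean space. Suppose its tangent cone at an interior point is a pair of multiplicity one planes meeting along a line.
\begin{itemize}
\item[{\rm(i)}] Must $N$ converge to this cone at a power rate?
\item[{\rm(ii)}] If not, what rate occurs instead?
\end{itemize}}
\medskip

The question is implicit in a good deal of earlier work, and as far as we know it has not been decided. Power rates for unions of planes are known in the following situations:
\begin{itemize}
\item in dimension two, by White \cite{Whit};
\item when points of high density leave no gaps along the axis, by Simon's method \cite{Sim2};
\item for Lipschitz two-valued minimal graphs, by Becker-Kahn \cite{BeKa};
\item for $m$-dimensional minimizers outside an $\mathcal H^{m-2}$-null set, by Krummel and Wickramasekera \cite{KrWi} and De Lellis, Minter and Skorobogatova \cite{DMS}.
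\end{itemize}
None of these applies at a general isolated singular point of a 3-fold.

The closest earlier result is due to Y.~Li \cite{Li}. He proves that for special Lagrangian 3-folds a tangent cone of this kind is unique, and his estimates bound the rate by a negative power of $\log(1/r)$. Collins and Li \cite{CoLi} had treated integrable cylinders over cones with smooth connected link, and Ye \cite{Ye} constructs isolated singularities with cylindrical tangent cones in higher dimensions. Chen and Lien \cite{ChLi} study logarithmic singularities modelled on obstructed Harvey--Lawson cones.

Our main results are in \S\ref{s5} and \S\ref{s6}. Write
\begin{equation}\label{sigma}
\sigma(r)=\exp\bigl(-\sqrt{\log(1/r)}\,\bigr).
\end{equation}
As $r\to0$ this decays more slowly than every power of $r$, and faster than every negative power of $\log(1/r)$. Corollary \ref{main} gives a special Lagrangian 3-fold in a ball in $\C^3$, smooth away from $0$, with tangent cone as in the Rate Problem. Its rescaled distance $d(r)$ from the cone and its density ratio $\Theta(r)$ satisfy
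\[
d(r)=\sigma(r)^{1+o(1)}\qquad\text{and}\qquad\Theta(r)-2=\sigma(r)^{4+o(1)}.
\]
So the answer to (i) is no.

Theorem \ref{geom} answers (ii) for the $\U(1)$-invariant special Lagrangian graphs of Joyce. Either $d(r)=O(r^\gamma)$ for every $\gamma<\frac12$, or the two formulae above hold, with the same exponents in every case. We do not prove such a dichotomy without symmetry. Theorem \ref{ribbon} shows that the slow rate persists when the boundary data are perturbed and one constant is adjusted. Corollary \ref{singset} gives the application to singular sets.

The key idea comes from Joyce's paper \cite{Joy} on special Lagrangian fibrations and its companions \cite{Joy123}. Reduction by a circle action with fixed points turns the problem into a nonlinear Cauchy--Riemann equation in the plane. The singularities become zeroes of one scalar function, they disappear when the moment map level is moved, and they can be created by varying a constant in the boundary data. Our examples belong to a family constructed in \cite[\S7]{Joy}, where rates of convergence are not considered. What we add is a blow-up analysis of Joyce's equation near a pair of planes.

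Three other debts should be recorded. The neck joining the planes contributes a logarithm, which also appears as a gluing obstruction in \cite{Li}. We separate growing, neutral and decaying modes in the manner of Merle and Zaag \cite{MeZa}. Rates of the form \eqref{sigma} are familiar from parabolic problems, as in Herrero and Vel\'azquez \cite{HeVe}.

Sections \ref{s2} and \ref{s3} give background, and state the results we need from \cite{Joy}. The new material starts in \S\ref{s4}, which compares a nearly planar solution at two consecutive scales. Section \ref{s5} iterates this comparison to prove the dichotomy. Section \ref{s6} shows that the slow case occurs, and draws some conclusions.

\section{Special Lagrangian geometry}\label{s2}

We recall a few standard facts. Our references are Harvey and Lawson \cite{HaLa} for calibrations, and Simon \cite{Sim3} for currents.

\subsection{Special Lagrangian 3-folds in $\C^3$}

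\begin{definition}
An oriented 3-dimensional submanifold of $\C^3$ is an \emph{SL $3$-fold} if it is calibrated by $\Re(\dd z_1\wedge\dd z_2\wedge\dd z_3)$. An \emph{SL cycle} in an open set $U\subset\C^3$ is an integral current calibrated by this form, with no boundary in $U$. SL cycles are area-minimizing.
\end{definition}

An SL 3-fold $N$ is minimal and Lagrangian. So the coordinate functions are harmonic on $N$, and an orthonormal basis of $T_zN$ is a unitary basis of $\C^3$. Writing $z^\perp$ for the normal part of the position vector, it follows that
\begin{equation}\label{slfacts}
\Delta_N|z_j-c|^2=2\quad(c\in\C),\qquad
|z^\perp|=\bigl|\vartheta|_N\bigr|,\quad\text{where }\vartheta=\textstyle\sum_j\Im(\bar z_j\,\dd z_j).
\end{equation}

\subsection{Rates of convergence}

\begin{definition}
Let $N$ be a multiplicity one SL cycle containing $0$, and $\mathbf C$ a cone. With $B_r$ the closed ball of radius $r$ about $0$, set
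\[
d(r)=r^{-1}\sup_{z\in N\cap B_r}\dist(z,\mathbf C),\qquad
\Theta(r)=\frac{\mathcal H^3(N\cap B_r)}{\frac43\pi r^3}.
\]
We say $N$ converges to $\mathbf C$ at a \emph{power rate} if $d(r)=O(r^\gamma)$ for some $\gamma>0$.
\end{definition}

The monotonicity formula reads
\begin{equation}\label{mono}
\Theta(r)-\Theta(0)=\frac3{4\pi}\int_{N\cap B_r}\frac{|z^\perp|^2}{|z|^5}\,\dd\mathcal H^3 .
\end{equation}

\section{$\U(1)$-invariant special Lagrangian 3-folds}\label{s3}

This section reviews the parts of \cite{Joy,Joy123} that we use. The circle acts on $\C^3$ by $(z_1,z_2,z_3)\mapsto(e^{i\phi}z_1,e^{-i\phi}z_2,z_3)$.

\subsection{The equations}

Given $a\in\R$ and real functions $u,v$ on a closed region $S\subset\R^2$, consider
\begin{equation}\label{graph}
\bigl\{z\in\C^3:|z_1|^2-|z_2|^2=2a,\ \ z_1z_2=v(x,y)+iy,\ \ z_3=x+iu(x,y),\ \ (x,y)\in S^\circ\bigr\}.
\end{equation}
Put $\rho_a=(v^2+y^2+a^2)^{1/2}$ and $\rho=\rho_0$, so that $|z_1|^2+|z_2|^2=2\rho_a$. By \cite[Prop.~4.1]{Joy}, where $\rho_a>0$ the set \eqref{graph} is a smooth SL 3-fold if
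\begin{equation}\label{cr}
u_x=v_y,\qquad v_x=-2\rho_au_y .
\end{equation}
Eliminating $u$ gives
\begin{equation}\label{veq}
(v_x/\rho_a)_x+2v_{yy}=0.
\end{equation}

The quotient of the moment map level has metric $|\dd(z_1z_2)|^2/2\rho_a+|\dd z_3|^2$, and the orbits have length $2\pi(2\rho_a)^{1/2}$. By \eqref{cr}, the metric induced on $S$ is $J(\dd x^2+\dd y^2/2\rho_a)$, where $J=1+v_y^2+v_x^2/2\rho_a$. Hence, after integrating over the orbits,
\begin{equation}\label{metric}
\dd\mathcal H^3=2\pi J\,\dd x\,\dd y,\qquad
|f\,\dd x+g\,\dd y|^2\,\dd\mathcal H^3=2\pi(f^2+2\rho_ag^2)\,\dd x\,\dd y.
\end{equation}

\begin{definition}\label{singsol}
A pair $u,v\in C^0(S)$ is a \emph{singular solution} if the following hold.
\begin{itemize}
\item[(a)] Away from the points $(x,0)$ with $v(x,0)=0$, the functions $u,v$ are smooth in $S^\circ$ and satisfy \eqref{cr} with $a=0$.
\item[(b)] The pair $(u,v)$ is the uniform limit as $a\to0_+$ of $C^2$ solutions $(u^a,v^a)$ of \eqref{cr}.
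\end{itemize}
We write $N$ for the set \eqref{graph} with $a=0$, and $N^a$ for the SL 3-fold defined by $(u^a,v^a)$.
\end{definition}

The singular solutions of \cite[Def.~4.3]{Joy} have these two properties.

\begin{lemma}\label{maxp}
Let $(u,v)$ be a singular solution on $S$.
\begin{itemize}
\item[{\rm(a)}] Let $\alpha\in\R$ and $c\in\C$. On any closed rectangle in $S$, the functions $v-\alpha y$ and $\rho-|x+iu-c|^2$ attain their maxima and minima on the boundary.
\item[{\rm(b)}] $N$ is a multiplicity one SL cycle in $\{z:(\Re z_3,\Im z_1z_2)\in S^\circ\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Regard \eqref{veq} as a linear equation with coefficient $1/\rho_a$. Then $v^a-\alpha y$ solves it. By \eqref{slfacts}, $\rho_a-|z_3-c|^2$ is harmonic on $N^a$. Part (a) follows from the maximum principle on letting $a\to0$.

For (b), multiply \eqref{veq} by $\eta^2v^a$, with $\eta$ a cutoff function, and use $(v^a)^2/\rho_a\le|v^a|$. By \eqref{metric}, the $N^a$ have locally bounded volume. So a subsequence converges to an SL cycle supported in $N$. Where $\rho>0$, interior elliptic estimates give $C^1$ convergence, so the multiplicity is one. The rest of $N$ lies in the $z_3$-axis, which is $\mathcal H^3$-null.
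\end{proof}

Dilations of $\C^3$ act on singular solutions by
\[
u^{[r]}(x,y)=r^{-1}u(rx,r^2y),\qquad v^{[r]}(x,y)=r^{-2}v(rx,r^2y).
\]
Accordingly we set $Q_r=\{|x|\le r,\ |y|\le r^2\}$ and $Q=Q_1$. Translating $x$, or adding a constant to $u$, translates $N$.

\subsection{Examples}

\begin{example}\label{planes}
For $\alpha\in\R$, the pair $u=\alpha x$, $v=\alpha y$ solves \eqref{cr} for every $a$. When $a=0$ it defines a cone $\mathbf C_\alpha=\Pi_+\cup\Pi_-$, where $\Pi_\pm$ is the part with $\pm y\ge0$. Explicitly, if $2\phi=\arg(\alpha+i)$, then
\[
\Pi_+=\bigl\{(e^{i\phi}\xi,e^{i\phi}\bar\xi,(1+i\alpha)x):\xi\in\C,\ x\in\R\bigr\},
\]
and $\Pi_-$ is obtained by replacing $e^{i\phi}$ by $ie^{i\phi}$. These are SL 3-planes meeting along a line. Throughout, $\lambda=\lambda(\alpha)=(1+\alpha^2)^{1/2}$.
\end{example}

Let $\mathcal B$ be the Banach space of pairs $\varphi=(\varphi^+,\varphi^-)$ of $2\pi$-periodic $C^{3,1/2}$ functions on $\R$ with equal mean values. For $b\in\R$, write $\varphi+b=(\varphi^++b,\varphi^-+b)$. The next theorem collects results from \cite[\S7.1--\S7.3]{Joy}; see in particular Lemma 7.2, Theorems 7.5--7.7 and 7.9, and Propositions 7.12 and 7.13 there.

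\begin{theorem}[Joyce]\label{joyce}
Let $S=\{|y|\le2\}$.
\begin{itemize}
\item[{\rm(a)}] For each $\varphi\in\mathcal B$ and $a\in\R$ there is a unique solution of \eqref{cr}, singular if $a=0$, which is $2\pi$-periodic in $x$ and has $u(0,0)=0$ and $v(x,\pm2)=\varphi^\pm(x)$. It depends continuously in $C^0(S)$ on $(\varphi,a)$. The function $v$ lies between the minimum and maximum of its boundary values, and its mean over $x$ is independent of $y$. When $a=0$ we write it as $v_\varphi$.
\item[{\rm(b)}] At each point of $S$, $v_{\varphi+b}$ is strictly increasing in $b$.
\item[{\rm(c)}] Fix $\varphi$. The $3$-folds with level $a$ and data $\varphi+b$, translated by $(0,0,ic)$, for $a,b,c\in\R$, are the fibres of an SL fibration of $\{|\Im z_1z_2|<2\}$.
\item[{\rm(d)}] Let $\varphi_t=(t\cos x,t\cos x)$ with $0<t\le1$. There is $b_t\in\R$ such that $v=v_{\varphi_t+b_t}$ has $v(x,0)\ge0$, with equality exactly when $x\in\pi+2\pi\Z$. Also $v(\pi+x,y)$ is even in $x$ and in $y$.
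\end{itemize}
\end{theorem}

\section{Solutions close to a pair of planes}\label{s4}

We now study singular solutions on $Q$ which are close to $\alpha y$. It is essential to allow different slopes on the two sides of the $x$-axis, and to allow the difference of slopes to be \emph{larger} than the remaining error, by a logarithmic factor.

\subsection{A priori estimates}

\begin{definition}\label{close}
Fix $\Lambda,K\ge1$. Let $E>0$ be small, and put $L=\log(1/E)$. A singular solution on $Q$ is \emph{$E$-close} to $\ell=\alpha y-k|y|$ if
\[
|\alpha|\le\Lambda,\qquad|k|\le KEL,\qquad|v-\ell|\le KE\ \text{ on }Q.
\]
In this case we set
\[
h=(v-\ell)/E,\qquad A=\arsinh(v/|y|)-\arsinh(\ell/|y|).
\]
Constants $C$ may depend on $\Lambda$, $K$ and the compact sets or test functions involved, but not on $E$.
\end{definition}

We have $|y|\le\rho\le C(|y|+E)$ and $|v-\ell|\le C\rho$. Also, the increment of $\arsinh$ over an interval of length $2s$ is at most $2\arsinh s$. Therefore
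\begin{equation}\label{basic}
\frac{h^2}\rho\le\frac C{|y|+E},\qquad
|A|\le2\arsinh\frac{KE}{2|y|},\qquad
\int_{-1}^1|A|\,\dd y\le CEL.
\end{equation}

\begin{lemma}\label{apriori}
Suppose $(u,v)$ is $E$-close to $\ell$.
\begin{itemize}
\item[{\rm(a)}] If $|x|\le\frac34$ and $E\le|y|\le\frac34$, then $|h_x|\le C|y|^{-1/2}$ and $|h_y|\le C|y|^{-1}$. For some $\beta>0$, $h$ is bounded in $C^{1,\beta}$ on each compact subset of $Q^\circ\setminus\{y=0\}$ when $E$ is small.
\item[{\rm(b)}] On each compact subset of $Q^\circ$ we have $\iint(h_x^2/\rho+h_y^2)\,\dd x\,\dd y\le CL$.
\item[{\rm(c)}] Let $\chi,\eta\in C_c^\infty(-1,1)$ with $\eta(0)=1$, and let $|y_1|\le1$. Then
\begin{gather}
\iint\chi''(x)\eta(y)A\,\dd x\,\dd y+2E\iint\chi(x)\eta''(y)h\,\dd x\,\dd y=4k\int\chi\,\dd x,\label{weakv}\\
\Bigl|\int\chi(x)\bigl(u(x,y_1)-u(x,0)\bigr)\,\dd x\Bigr|\le CEL.\label{weaku}
\end{gather}
\end{itemize}
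\end{lemma}

\begin{proof}
(a) Off the axis, $(h_x/\rho)_x+2h_{yy}=0$. Near a point $(x_0,y_0)$ with $|y_0|\ge E$, use the variables $X=(x-x_0)/|y_0|^{1/2}$ and $Y=y/|y_0|$. On a box of fixed size the equation becomes
\[
\bigl(|y_0|\rho^{-1}h_X\bigr)_X+2h_{YY}=0.
\]
The coefficient is bounded above and below, and is a uniformly Lipschitz function of $(Y,h)$. The De Giorgi--Nash estimate \cite[Th.~8.24]{GiTr} bounds $h$, and so the coefficient, in $C^{0,\beta}$. Then \cite[Th.~8.32]{GiTr} bounds $h$ in $C^{1,\beta}$. Rescaling gives (a).

(b) For small $a$ put $h^a=(v^a-\ell)/E$, so that $|h^a|\le K+1$. The function $\ell$ is independent of $x$, and $\ell''=-2k\delta_0$. Testing \eqref{veq} with $\zeta^2h^a$, for a cutoff function $\zeta$, gives
\[
\iint\zeta^2\Bigl(\frac{(h^a_x)^2}{\rho_a}+2(h^a_y)^2\Bigr)\le C\iint_Q(h^a)^2\Bigl(1+\frac1{\rho_a}\Bigr)+\frac{C|k|}E .
\]
The first inequality of \eqref{basic} holds for $h^a$ and $\rho_a$ too, so the right hand side is at most $CL$. Now let $a\to0$, using weak lower semicontinuity on compact sets off the axis.

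(c) Define $A^a$ like $A$, using $v^a$ for $v$ and $(y^2+a^2)^{1/2}$ for the denominators $|y|$. Then $A^a_x=v^a_x/\rho_a$, so
\[
A^a_{xx}+2v^a_{yy}=0\qquad\text{and}\qquad u^a_y=-\tfrac12A^a_x .
\]
Integrate the first equation against $\chi(x)\eta(y)$, using $\int\eta''\ell\,\dd y=-2k$. Integrate the second against $\chi(x)$ between $y=0$ and $y=y_1$. As $|A^a|\le C\log(2/|y|)$, we may let $a\to0$ by dominated convergence. This gives \eqref{weakv}, and with \eqref{basic} it gives \eqref{weaku}.
\end{proof}

\subsection{The limiting linear problem}

Off the axis, the linearization of \eqref{veq} at $v=\alpha y$ is
\[
\mathcal L_\alpha h=\frac{h_{xx}}{\lambda|y|}+2h_{yy}=0 .
\]
The next result finds the condition that holds \emph{on} the axis. It is the main analytic step of the paper.

\begin{proposition}\label{compact}
Take a sequence of singular solutions, $E_n$-close to $\alpha_ny-k_n|y|$, with
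\[
E_n\to0,\qquad\alpha_n\to\alpha,\qquad k_n/(E_nL_n)\to\kappa .
\]
Then a subsequence of the $h_n$ converges locally uniformly on $Q^\circ$, and locally in $C^1$ off the axis, to a continuous function $h_\infty$. It satisfies $\mathcal L_\alpha h_\infty=0$ for $y\ne0$, and
\[
h_\infty(x,0)=\lambda\kappa x^2+cx+b\qquad\text{for some }b,c\in\R.
\]
\end{proposition}

\begin{proof}
Off the axis $\rho_n/|y|\to\lambda$, so the claims there follow from Lemma \ref{apriori}(a). To treat the axis, fix a small $\epsilon>0$; a diagonal argument removes it at the end. We omit the index $n$ from $h,v,E,L,k$.

\smallskip\noindent\emph{Step 1: a thin strip.} On $E^{1/2}\le|y|\le L^{-2}$ we have $\rho\le C|y|$. The interval $[E^{1/2},L^{-2}]$ has measure at least $L/3$ with respect to $\dd y/y$. So by Lemma \ref{apriori}(b) there are $y^+$ and $y^-$, with $\pm y^\pm$ in this interval, such that
\[
\int_{|x|\le1-\epsilon}h_x(x,y^\pm)^2\,\dd x\le C .
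\]
Thus $h(\cdot,y^\pm)$ are bounded in $C^{0,1/2}$. Passing to a subsequence, $h(\cdot,y^+)$ converges uniformly to a continuous function $w$.

Let $|x_0|\le1-2\epsilon$. By Lemma \ref{apriori}(b) again, there are $x'<x_0<x''$, both within $L^{-1/2}$ of $x_0$, such that
\[
\int_{|y|\le1/2}h_y^2\,\dd y\le CL^{3/2}\qquad\text{on }x=x'\text{ and on }x=x''.
\]
By the Cauchy--Schwarz inequality, $h$ oscillates by at most $CL^{-1/4}$ on each side of the rectangle $[x',x'']\times[y^-,y^+]$. On this rectangle $h$ differs from $(v-\alpha_ny)/E$ by $|ky|/E\le C/L$. So by Lemma \ref{maxp}(a), $h$ oscillates by at most $CL^{-1/4}$ on the whole rectangle. Therefore
\begin{equation}\label{strip}
\sup\bigl\{|h(x,y)-w(x)|:|x|\le1-2\epsilon,\ y^-\le y\le y^+\bigr\}\longrightarrow0.
\end{equation}

\smallskip\noindent\emph{Step 2: leaving the strip.} Let $\delta>0$ and $|x_0|\le1-3\epsilon$. On the rectangle $|x-x_0|\le\epsilon$, $y^+\le y\le1$, consider
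\[
G=w(x_0)+\delta+M\bigl((x-x_0)^2+8\sqrt y\,\bigr).
\]
As $|h|\le K$ and $w$ is uniformly continuous, we can choose $M$, independent of $n$ and $x_0$, so that $h\le G$ on the boundary for large $n$. In the interior,
\[
h_{xx}/\rho-Evh_x^2/\rho^3+2h_{yy}=0.
\]
Suppose $h-G$ has an interior maximum. At that point $|h_x|\le2M$, $h_{xx}\le2M$ and $h_{yy}\le-2My^{-3/2}$. Since $|v|\le\rho$ and $\rho\ge y\ge E^{1/2}$, the equation gives
\[
0\le\bigl(2M+4M^2E^{3/4}-4M\bigr)y^{-3/2},
\]
which is false for large $n$. So $h\le G$.

The same argument bounds $h$ from below, and by \eqref{strip} it also applies for $y\le y^-$. Hence for large $n$,
\begin{equation}\label{modulus}
|h(x,y)-w(x)|\le\delta+8M|y|^{1/2}\qquad\text{for }|x|\le1-3\epsilon,\ |y|\le1.
\end{equation}
Together with convergence off the axis, this proves locally uniform convergence, with $h_\infty(x,0)=w(x)$.

\smallskip\noindent\emph{Step 3: finding $w$.} Take $\eta=1$ near $0$ in \eqref{weakv}. Fix a large $T$ and a small $y_0>0$. By \eqref{basic}, the regions $|y|\le TE$ and $|y|\ge y_0$ contribute $O(E)$ to $\int\eta A\,\dd y$, with a constant depending on $T$ and $y_0$. On the remaining region, the mean value theorem gives
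\[
A=\frac{Eh}{|y|}\Bigl(\frac1\lambda+O(T^{-1})+o(1)\Bigr),
\]
and $\int_{TE}^{y_0}\dd y/y=L+O(1)$. Let $n\to\infty$ using \eqref{modulus}, then $T\to\infty$ and $y_0\to0$, and then $\delta\to0$. We find that
\[
\frac1{EL}\int\eta A\,\dd y\longrightarrow\frac{2w(x)}\lambda\qquad\text{locally uniformly in }x.
\]
Dividing \eqref{weakv} by $EL$ now yields $\frac2\lambda\int\chi''w=4\kappa\int\chi$ for all $\chi$. So $w''=2\lambda\kappa$.
\end{proof}

The solutions of $\mathcal L_\alpha h=0$ that we need are $x$, $y$, $|y|$ and
\begin{equation}\label{H}
H_\alpha=\lambda x^2-|y|\log|y|,\qquad\text{which satisfies}\quad
H_\alpha^{[r]}=H_\alpha+2\log(1/r)\,|y| .
\end{equation}
Solutions vanishing on the axis have the following expansion.

\begin{lemma}\label{linear}
Let $|\alpha|\le\Lambda$. Suppose $h\in C^0(Q^\circ)$ has $|h|\le1$ and $h(x,0)=0$, and $\mathcal L_\alpha h=0$ for $y\neq0$. Then there are $\tilde\alpha,\tilde k$ with $|\tilde\alpha|+|\tilde k|\le C$ such that
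\[
\bigl|h-\tilde\alpha y+\tilde k|y|\bigr|\le C\theta^3\quad\text{on }Q_\theta,\quad\text{for all }0<\theta\le\tfrac12 .
\]
Here $C$ depends only on $\Lambda$.
\end{lemma}

\begin{proof}
Work on one side of the axis. Regard $g=h/|y|$ as a function of $(X,\xi)\in\R\times\R^4$, where $X=\lambda^{1/2}x$ and $|\xi|^2=2|y|$. A calculation gives $\mathcal L_\alpha h=\Delta g$, so $g$ is harmonic for $\xi\ne0$.

As $|g|\le2|\xi|^{-2}$, the $L^1$ norm of $g$ is bounded. Also $g=o(|\xi|^{-2})$ as $\xi\to0$, locally uniformly in $X$. Testing with functions cut off at $|\xi|\sim s$ and letting $s\to0$ shows that $g$ is harmonic across $\xi=0$. Interior estimates bound $g$ and $\nabla g$ over $Q_{1/2}$. Hence $h=g(0)|y|+O(\theta^3)$ on this half of $Q_\theta$. The two values of $g(0)$ determine $\tilde\alpha$ and $\tilde k$.
\end{proof}

\subsection{Passing to a smaller scale}

\begin{definition}\label{model}
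For $|k|<1$ define $\psi(k)=k/\log(1/|k|)$, with $\psi(0)=0$. Then $\psi$ is $C^1$ and $\psi'(0)=0$. For $p=(c,\alpha,k)$ define the \emph{model function}
\[
P_p=cx+\alpha y-k|y|+\psi(k)H_\alpha .
\]
For $v\in C^0(Q)$ put
\[
R(v,p)=\sup_Q|v-P_p|,\qquad E(v,p)=R(v,p)+|c|+|\psi(k)| .
\]
\end{definition}

Evaluating $P_p$ at $(0,\pm1)$ and $(\pm1,0)$ shows that, for any $\alpha_*\in\R$,
\begin{equation}\label{params}
\max\bigl(|c|,|\alpha-\alpha_*|,|k|\bigr)\le R(v,p)+\sup_Q|v-\alpha_*y| .
\end{equation}

\begin{proposition}\label{step}
Given $\Lambda$ there is $C_0\ge1$ with the following property. Let $0<\theta\le\frac12$ and $\delta>0$, and put $\tau=\log(1/\theta)$. Then there is $s>0$ such that the following holds.

Let $(u,v)$ be a singular solution on $Q$ with $v(0,0)=0$. Let $p=(c,\alpha,k)$ with $|\alpha|\le\Lambda$, and write $R=R(v,p)$ and $E=E(v,p)$. If $R+|c|+|k|\le s$, then there is $p'=(c',\alpha',k')$ with
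\begin{align}
R(v^{[\theta]},p')&\le C_0\theta R+\delta E,\label{stepR}\\
|c'-c/\theta|&\le R/\theta+\delta E,\label{stepc}\\
|\alpha'-\alpha|+|k'-k+2\tau\psi(k)|&\le C_0R+\delta E.\label{stepk}
\end{align}
If also $v(x,0)\ge0$ for $|x|\le1$, we may take $c'=0$.
\end{proposition}

\begin{proof}
When $E=0$ we take $p'=p$. It is enough to consider a sequence of pairs $(v,p)$ with $E>0$ and $R+|c|+|k|\to0$, and to find $p'$ along a subsequence with $o(E)$ in place of $\delta E$. We may assume that
\[
\alpha\to\alpha_\infty,\qquad R/E\to R_\infty,\qquad c/E\to c_\infty,\qquad\psi(k)/E\to\kappa .
\]

Put $L=\log(1/E)$ and $t=|\psi(k)|/E\le1$. If $k\ne0$, then
\[
\log(1/|k|)=(1+o(1))\log(1/|\psi(k)|)=(1+o(1))\bigl(L+\log(1/t)\bigr).
\]
Since $t\log(1/t)$ is bounded, $k/(EL)\to\kappa$. So $v$ is $E$-close to $\alpha y-k|y|$, with $K$ depending only on $\Lambda$, and Proposition \ref{compact} applies.

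It shows that $(v-P_p)/E$ converges locally uniformly to a solution $\tilde h$ of $\mathcal L_{\alpha_\infty}\tilde h=0$ with $|\tilde h|\le R_\infty$. On the axis, the quadratic term is cancelled by $\kappa H_{\alpha_\infty}$, and the constant term vanishes as $v(0,0)=0$. Thus $\tilde h(x,0)=\tilde cx$, with $|\tilde c|\le R_\infty$. Lemma \ref{linear}, applied to $\tilde h-\tilde cx$, gives $\tilde\alpha,\tilde k$ with
\[
|\tilde\alpha|+|\tilde k|\le C_0R_\infty,\qquad
\bigl|\tilde h-\tilde cx-\tilde\alpha y+\tilde k|y|\bigr|\le C_0R_\infty\theta^3\quad\text{on }Q_\theta .
\]
Define
\[
c'=(c+E\tilde c)/\theta,\qquad\alpha'=\alpha+E\tilde\alpha,\qquad k'=k-2\tau\psi(k)+E\tilde k .
\]
Then \eqref{stepc} and \eqref{stepk} hold. By \eqref{H},
\[
\sup_Q\bigl|v^{[\theta]}-c'x-\alpha'y+k'|y|-\psi(k)H_\alpha\bigr|\le C_0\theta R+o(E).
\]
Now $k'-k$ and $\alpha'-\alpha$ are $O(E)$, and $\psi'(0)=0$. So $\psi(k')H_{\alpha'}-\psi(k)H_\alpha=o(E)$, which proves \eqref{stepR}.

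Finally, $v(x,0)/E$ converges to $\lambda\kappa x^2+(c_\infty+\tilde c)x$. If $v(x,0)\ge0$, this forces $c_\infty+\tilde c=0$. Then $c'=o(E)$, and we may replace $c'$ by $0$.
\end{proof}

\subsection{Discussion}

The parameter $k$ measures a rotation of $\Pi_+$ and $\Pi_-$ in opposite directions, after which they meet only at the origin. Each plane can be rotated freely by itself. In a graph \eqref{graph}, however, the two are joined along the $x$-axis by a neck of radius about $|v(x,0)|^{1/2}$.

Proposition \ref{compact} says that the rotation forces this neck open, with $v(x,0)\approx\lambda\psi(k)x^2$. By \eqref{H}, the neck in turn rotates the planes back as the scale decreases. With $t=\log(1/r)$, these two effects suggest the equation
\[
\frac{\dd k}{\dd t}=-\frac{2k}{\log(1/|k|)},
\]
whose solutions have $\log(1/|k|)\sim2\sqrt t$. The next section makes this rigorous.

\section{The rate of convergence}\label{s5}

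Let $(u,v)$ be a singular solution near the origin with $u(0,0)=v(0,0)=0$, and let $\alpha_*\in\R$. Define
\[
D(r)=r^{-2}\sup_{Q_r}|v-\alpha_*y|=\sup_Q\bigl|v^{[r]}-\alpha_*y\bigr| .
\]
We first find the possible behaviours of $v$, and then translate them into statements about $N$.

\subsection{A dichotomy for $v$}

\begin{theorem}\label{dich}
Suppose $D(r)\to0$ as $r\to0$. Then exactly one of the following holds.
\begin{itemize}
\item[{\rm(i)}] $D(r)=O(r^\gamma)$ for every $\gamma<1$.
\item[{\rm(ii)}] $D(r)=\sigma(r)^{2+o(1)}$, and for one choice of sign,
\begin{equation}\label{traces}
v(x,0)=\pm x^2\sigma(|x|)^{2+o(1)},\qquad
v(0,y)-\alpha_*y=\mp|y|\,\sigma(|y|^{1/2})^{2+o(1)} .
\end{equation}
Moreover, uniformly for $|x|\le r/2$ and $r^2/4\le|y|\le r^2/2$,
\begin{equation}\label{euler}
|xv_x+2yv_y-2v|=r^2\sigma(r)^{2+o(1)} .
\end{equation}
\end{itemize}
\end{theorem}

\begin{proof}
Fix $\gamma\in(0,1)$. We show that either $D(r)=O(r^\gamma)$ or (ii) holds. This is enough, as the two are incompatible. Put $\Lambda=|\alpha_*|+1$, and choose $\theta$ with $C_0\theta\le\frac14$ and $2C_0\theta<\theta^\gamma$.

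\smallskip\noindent\emph{Step 1: the iteration.} Let $r_0$ be small, $r_j=\theta^jr_0$ and $p_0=(0,\alpha_*,0)$. Given $p_j=(c_j,\alpha_j,k_j)$, write
\[
R_j=R(v^{[r_j]},p_j),\qquad e_j=|\psi(k_j)|,\qquad E_j=R_j+|c_j|+e_j,
\]
and obtain $p_{j+1}$ from Proposition \ref{step} with some $\delta\le\frac1{12}$. By \eqref{params},
\[
E_j\le R_j+|c_j|+|k_j|\le3R_j+2D(r_j),
\]
and so $R_{j+1}\le\frac12R_j+D(r_j)$. If $r_0$ is small, the hypotheses of the proposition therefore hold for all $j$. Also $R_j,c_j,k_j\to0$ and $\alpha_j\to\alpha_*$.

Hence we may let $\delta$ tend to $0$ with $j$, so that the terms $\delta E$ in \eqref{stepR}--\eqref{stepk} are $o(E_j)$. As $k_{j+1}-k_j=O(E_j)$ and $\psi'(0)=0$, we also have
\begin{equation}\label{neutral}
e_{j+1}=e_j+o(E_j).
\end{equation}

\smallskip\noindent\emph{Step 2: the growing mode is negligible.} Fix $\epsilon>0$ and put $Z_j=|c_j|-2R_j-\epsilon e_j$. Suppose $Z_j>0$ for some large $j$. Then $E_j\le C|c_j|$, with $C$ depending on $\epsilon$. By \eqref{stepR}, \eqref{stepc} and \eqref{neutral},
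\[
Z_{j+1}\ge2(|c_j|-R_j)-\tfrac12R_j-\epsilon e_j-o(E_j)
\ge Z_j+\tfrac34|c_j|-o(|c_j|)\ge\tfrac32Z_j .
\]
Repeating this contradicts $c_j\to0$. So $Z_j\le0$ for all large $j$. As $\epsilon$ is arbitrary,
\begin{equation}\label{unstable}
|c_j|\le2R_j+o(e_j).
\end{equation}

\smallskip\noindent\emph{Step 3: the case that $e_j\le R_j$ for all large $j$.} Then $E_j\le CR_j$, so $R_{j+1}\le qR_j$ for large $j$, where $q=2C_0\theta$. Hence $E_j=O(q^j)$. Summing \eqref{stepk} gives $|\alpha_j-\alpha_*|+|k_j|=O(q^j)$. Thus $D(r_j)=O(q^j)$, and $D(r)=O(r^\gamma)$.

\smallskip\noindent\emph{Step 4: the case that $e_j>R_j$ for arbitrarily large $j$.} For such $j$ we have $E_j\le5e_j$ by \eqref{unstable}. So \eqref{stepR} and \eqref{neutral} give
\[
R_{j+1}/e_{j+1}\le\tfrac12R_j/e_j+o(1).
\]
The inequality $e_j>R_j$ therefore persists, and $R_j=o(e_j)$. By \eqref{unstable}, $c_j=o(e_j)$ too. Now \eqref{stepk} becomes
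\begin{equation}\label{ode}
k_{j+1}=k_j-(2\tau+o(1))\psi(k_j),\qquad\alpha_{j+1}-\alpha_j=o(e_j).
\end{equation}
So $k_j$ has a fixed sign for large $j$, and $L_j=\log(1/|k_j|)$ satisfies
\[
L_{j+1}-L_j=(2\tau+o(1))/L_j .
\]
Hence $L_j^2=(4\tau+o(1))j=(4+o(1))\log(1/r_j)$. Thus both $|k_j|$ and $e_j$ equal $\sigma(r_j)^{2+o(1)}$.

Summing \eqref{ode} from $j$ onwards gives $\alpha_j-\alpha_*=o(|k_j|)$. Consequently, uniformly on $Q$,
\[
v^{[r_j]}=\alpha_*y-k_j|y|+o(|k_j|),\qquad
v^{[r_j]}(x,0)=\lambda(\alpha_*)\psi(k_j)x^2+o(e_j).
\]
The first formula gives the rate of $D$. Using the two formulae for $\theta\le|x|\le1$ and $\theta^2\le|y|\le1$ gives \eqref{traces}.

Lastly, $(v^{[r_j]}-\alpha_jy+k_j|y|)/\psi(k_j)$ converges uniformly to $H_{\alpha_*}$. By Lemma \ref{apriori}(a), it converges locally in $C^1$ off the axis. The operator $x\partial_x+2y\partial_y-2$ annihilates $y$ and $|y|$, and sends $H_{\alpha_*}$ to $-2|y|$. This proves \eqref{euler}.
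\end{proof}

\subsection{Distance and density}

To pass from $v$ to $N$ we must control $u$, including inside the neck.

\begin{lemma}\label{ubound}
Let $(u,v)$ be a singular solution on $Q$ with $u(0,0)=0$. Suppose $|v-\alpha y|\le E$ on $Q$, where $|\alpha|\le\Lambda$ and $E>0$ is small. Then $|u-\alpha x|\le CE^{1/2}$ on $Q_{1/2}$.
\end{lemma}

\begin{proof}
The solution is $E$-close to $\alpha y$. Let $|x|\le\frac34$. By \eqref{cr} and Lemma \ref{apriori}(a), we have $|u_x-\alpha|\le CE$ on $y=\pm\frac12$, and $|u_y|\le CE|y|^{-3/2}$ for $E\le|y|\le\frac34$. Integrating, there are constants $u^\pm$ with
\[
|u-\alpha x-u^\pm|\le CE^{1/2}\qquad\text{for }E\le\pm y\le\tfrac34 .
\]
By \eqref{weaku}, $|u^+-u^-|\le CE^{1/2}$.

Now let $|x_0|\le\frac12$ and $|y_0|<E$, and put $c=x_0+iu(x_0,y_0)$. The function $\rho-|x+iu-c|^2$ is nonnegative at $(x_0,y_0)$. By Lemma \ref{maxp}(a), it is nonnegative at some boundary point of $[x_0-\frac14,x_0+\frac14]\times[-E,E]$. There $|x+iu-c|^2\le\rho\le CE$, so this point has $|y|=E$.

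Hence $|u-\alpha x-u^+|\le CE^{1/2}$ at $(x_0,y_0)$ as well. Taking $(x_0,y_0)=(0,0)$ shows that $|u^+|\le CE^{1/2}$, and the lemma follows.
\end{proof}

Here is our answer to part (ii) of the Rate Problem.

\begin{theorem}\label{geom}
Let $N$ be defined by a singular solution near the origin with $u(0,0)=v(0,0)=0$. Define $d(r)$ using the cone $\mathbf C_{\alpha_*}$. Then $d(r)\to0$ if and only if $D(r)\to0$.

Suppose this holds. Then the tangent cone of $N$ at $0$ is $\mathbf C_{\alpha_*}$ with multiplicity one. According to the two cases of Theorem \ref{dich}, either
\begin{itemize}
\item[{\rm(i)}] $d(r)=O(r^\gamma)$ for every $\gamma<\frac12$; or
\item[{\rm(ii)}] $0$ is an isolated singular point of $N$, and
\[
d(r)=\sigma(r)^{1+o(1)},\qquad\Theta(r)-2=\sigma(r)^{4+o(1)} .
\]
\end{itemize}
\end{theorem}

\begin{proof}
Write $\alpha=\alpha_*$. The quadratic form $F(z)=\Re z_1z_2-\alpha\Im z_1z_2$ vanishes on $\mathbf C_\alpha$, and equals $v-\alpha y$ on $N$. So for $z\in N$,
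\begin{equation}\label{quad}
|v-\alpha y|\le C\dist(z,\mathbf C_\alpha)\bigl(\rho^{1/2}+\dist(z,\mathbf C_\alpha)\bigr).
\end{equation}

Suppose $d(r)\to0$. The part of $\mathbf C_\alpha$ over $\{|x|\le2r,\ |y|\le2r^2\}$ lies in $B_{3\lambda r}$. So for small $r$, no point of $N$ over $Q_r$ has $|z|=4\lambda r$. The part of $N$ over $Q_r$ is connected and contains $0$, so it lies in $B_{4\lambda r}$. Then \eqref{quad} gives $D(r)\le Cd(4\lambda r)\to0$.

Conversely, suppose $D(r)\to0$. A point $z\in N\cap B_r$ lies over $Q_r$. Write $(z_1,z_2)=(\zeta e^{i\phi},\zeta e^{-i\phi})$ with $\zeta^2=v+iy$. One square root $\zeta'$ of $\alpha y+iy$ has $|\zeta-\zeta'|^2\le|v-\alpha y|$. Hence
\[
\dist(z,\mathbf C_\alpha)\le\sqrt2\,|v-\alpha y|^{1/2}+|u-\alpha x| .
\]
Lemma \ref{ubound}, applied at scale $2r$, gives
\begin{equation}\label{dupper}
d(r)\le CD(2r)^{1/2}.
\end{equation}
This proves the equivalence. By Lemma \ref{apriori}(a), the rescalings of $N$ converge in $C^1$ off the axis. So the tangent cone has multiplicity one, and $\Theta(0)=2$.

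Case (i) follows from \eqref{dupper}, so assume case (ii). By \eqref{traces}, $v(x,0)\ne0$ for small $x\ne0$, so the singularity is isolated. For small $r$, the points of $N$ over $(r/2\lambda,0)$ lie in $B_r$. They have $\rho=|v|$, so \eqref{quad} shows that their distance from $\mathbf C_\alpha$ is at least $C^{-1}|v|^{1/2}$. With \eqref{traces} and \eqref{dupper}, this gives $d(r)=\sigma(r)^{1+o(1)}$.

\smallskip
It remains to estimate the density. On $N$,
\[
\vartheta=(v\,\dd y-y\,\dd v)/\rho+x\,\dd u-u\,\dd x=f\,\dd x+g\,\dd y .
\]
Putting $\tilde u=u-\alpha x$ and $\tilde v=v-\alpha y$, and using \eqref{cr}, we get
\[
f=-\frac{yv_x}\rho+x\tilde v_y-\tilde u,\qquad
g=\frac{2\tilde v-xv_x-2y\tilde v_y}{2\rho}=\frac{2v-xv_x-2yv_y}{2\rho}.
\]
By \eqref{slfacts} and \eqref{metric},
\[
|z^\perp|^2\,\dd\mathcal H^3=2\pi(f^2+2\rho g^2)\,\dd x\,\dd y .
\]
The part of $N$ over the region in \eqref{euler} lies in $B_{Cr}$. So \eqref{euler} and \eqref{mono} give $\Theta(Cr)-2\ge\sigma(r)^{4+o(1)}$.

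For the upper bound, replace $(u,v)$ by $(u^{[r]},v^{[r]})$, which is $D(r)$-close to $\alpha y$. On $Q_{1/2}$,
\[
f^2+2\rho g^2\le C\bigl(v_x^2/\rho+\tilde v_y^2+\tilde v^2/\rho+\tilde u^2\bigr).
\]
By \eqref{basic} and Lemma \ref{apriori}(b), the first three terms have integral at most $CD^2\log(1/D)=\sigma(r)^{4+o(1)}$.

To treat the fourth, fix $\chi\in C_c^\infty(-\frac12,\frac12)$ with $\int\chi=1$, and put $\mu(r)=\int\chi(x)\tilde u^{[r]}(x,0)\,\dd x$. We have $\tilde u_x=\tilde v_y$. So the Poincar\'e inequality in $x$ and \eqref{weaku} give
\[
\bigl\|\tilde u^{[r]}-\mu(r)\bigr\|_{L^2(Q_{1/2})}\le\sigma(r)^{2+o(1)} .
\]
Comparing this at scales $r$ and $r/2$ gives $|\mu(r)-\frac12\mu(r/2)|\le\sigma(r)^{2+o(1)}$. By Lemma \ref{ubound}, $\mu$ is bounded. Summing a geometric series therefore gives $|\mu(r)|\le\sigma(r)^{2+o(1)}$, and the fourth term satisfies the same bound as the others.

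By \eqref{mono}, we conclude that $\Theta(r/2)-\Theta(r/4)\le\sigma(r)^{4+o(1)}$. Summing over dyadic radii loses only a factor $O\bigl(\sqrt{\log(1/r)}\,\bigr)$. Hence $\Theta(r)-2\le\sigma(r)^{4+o(1)}$.
\end{proof}

\section{Singularities with the slow rate}\label{s6}

We have yet to show that case (ii) ever happens. We give a sufficient condition at a single scale, and verify it for the solutions of Theorem \ref{joyce}(d) and all those near them.

\subsection{A sufficient condition}

\begin{proposition}\label{criterion}
There is $\epsilon_0>0$ with the following property. Let $(u,v)$ be a singular solution on $Q$ with $u(0,0)=v(0,0)=0$, and $v(x,0)\ge0$ for $|x|\le1$. Suppose that
\[
\sup_Q\bigl|v+k_0|y|\bigr|<\epsilon_0k_0\qquad\text{for some }k_0\in(0,\epsilon_0).
\]
Then there is $\alpha_*$ for which $D(r)\to0$ and case {\rm(ii)} holds.
\end{proposition}

\begin{proof}
Take $\Lambda=1$ in Proposition \ref{step}, and fix $\theta$ with $C_0\theta\le\frac14$. Put $C_1=C_0+1$, and fix $\delta\le\frac14$ with $(1+4C_1)\delta\le\tau$. Start from $p_0=(0,0,k_0)$, and apply the last part of the proposition repeatedly to get $p_j=(0,\alpha_j,k_j)$. Write
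\[
R_j=R(v^{[\theta^j]},p_j),\quad e_j=\psi(k_j),\quad M_j=k_j+4C_1R_j,\quad m_j=k_j-4C_1R_j .
\]
We have $R_0\le\epsilon_0k_0+2k_0/\log(1/\epsilon_0)$. So for small $\epsilon_0$ we have $m_0>0$ and $M_0\le2\epsilon_0$.

Suppose inductively that $m_j>0$, $M_j\le M_0$ and $|\alpha_j|\le M_0-M_j$. Then $k_j>0$, and Proposition \ref{step} applies. It gives
\[
R_{j+1}\le\tfrac12R_j+\delta e_j,\qquad
|\alpha_{j+1}-\alpha_j|+|k_{j+1}-k_j+2\tau e_j|\le C_1R_j+\delta e_j .
\]
By the choice of $\delta$, it follows that
\begin{equation}\label{lyap}
M_{j+1}\le M_j-C_1R_j-\tau e_j,\qquad m_{j+1}\ge m_j+C_1R_j-3\tau e_j .
\end{equation}
The first inequality implies $|\alpha_{j+1}-\alpha_j|\le M_j-M_{j+1}$. In the second, substitute $e_j=(m_j+4C_1R_j)/L_j$, where $L_j=\log(1/k_j)$. For small $\epsilon_0$ we have $L_j\ge12\tau$, and we obtain
\begin{equation}\label{lower}
m_{j+1}\ge(1-3\tau/L_j)\,m_j>0 .
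\end{equation}
This completes the induction.

By \eqref{lyap}, $\sum_j(R_j+e_j)<\infty$. So $R_j,k_j\to0$, and $\alpha_j$ converges to some $\alpha_*$. Hence $D(r)\to0$. By \eqref{params}, $D(\theta^j)\ge k_j-R_j\ge m_j$. As $L_j\to\infty$, \eqref{lower} shows that $m_j$ does not decay geometrically. This excludes case (i) of Theorem \ref{dich}.
\end{proof}

\subsection{An open family of examples}

Let $\varphi\in\mathcal B$. By Theorem \ref{joyce}(a),(b), the function $b\mapsto\min_xv_{\varphi+b}(x,0)$ is continuous, strictly increasing and unbounded in both directions. So it has a unique zero $b(\varphi)$, which depends continuously on $\varphi$.

Let $N_\varphi$ be the SL cycle with level $a=0$ and data $\varphi+b(\varphi)$. It is a fibre of the fibration in Theorem \ref{joyce}(c), lying on an edge of the set of singular fibres. Note that $b(\varphi_t)=b_t$.

\begin{theorem}\label{ribbon}
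For each sufficiently small $t>0$, there is a neighbourhood $\mathcal U$ of $\varphi_t$ in $\mathcal B$ with the following property. For every $\varphi\in\mathcal U$, the cycle $N_\varphi$ has singular points. After translation to the origin, each of them satisfies case {\rm(ii)} of Theorems \ref{dich} and \ref{geom}, for some $\alpha_*$.
\end{theorem}

\begin{proof}
Write $v^t=v_{\varphi_t+b_t}$. This function lies between $b_t-t$ and $b_t+t$, and vanishes at $(\pi,0)$. So $|b_t|\le t$ and $|v^t|\le2t$. We first find the limit of $v^t/t$ as $t\to0$.

On $\frac12\le|y|\le2$, equation \eqref{veq} is uniformly elliptic, so $v^t/t$ is uniformly H\"older continuous up to $y=\pm2$, by \cite[Th.s~8.24, 8.29]{GiTr}. On translates of $Q$ we apply Proposition \ref{compact}, with $E=t$ and $\ell=0$. Thus any sequence $t\to0$ has a subsequence along which $v^t/t$ converges uniformly on $|y|\le2$. The limit $h$ is periodic, and $\mathcal L_0h=0$ for $y\ne0$.

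The function $h(x,0)$ is affine, periodic and zero at $\pi$, so it vanishes. The mean of $h$ over $x$ is independent of $y$, so $b_t/t\to0$ and $h(x,\pm2)=\cos x$. By the maximum principle,
\[
h=Y(|y|)\cos x,\qquad\text{where}\quad Y(y)=Y_0\sum_{n\ge0}\frac{y^{n+1}}{2^n\,n!\,(n+1)!} .
\]
Here $2yY''=Y$, and $Y_0>0$ is fixed by $Y(2)=1$. As the limit is unique, $v^t/t\to h$ uniformly as $t\to0$.

On $Q_r$ we have $h(\pi+x,y)=-Y_0|y|+O(r^4)$. Fix $r$ small, and then $t$ small, and put $k_0=tY_0$. Then $k_0<\epsilon_0$, and
\begin{equation}\label{open}
\sup_Q\bigl|r^{-2}v(x_0+rx,r^2y)+k_0|y|\bigr|<\epsilon_0k_0
\end{equation}
holds with $v=v^t$ and $x_0=\pi$.

As $\varphi\to\varphi_t$ in $\mathcal B$, the functions $v=v_{\varphi+b(\varphi)}$ converge uniformly to $v^t$. They are nonnegative on the axis and have zeroes there. By Theorem \ref{joyce}(d), these zeroes $x_0$ tend to $\pi$ modulo $2\pi$. So for $\varphi$ near $\varphi_t$, \eqref{open} holds at every zero. Proposition \ref{criterion} now applies at each of them. Elsewhere $N_\varphi$ is smooth.
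\end{proof}

Take $\varphi=\varphi_t$, and translate the singular point over $(\pi,0)$ to the origin. Then $v$ is even in $y$, so $\alpha_*=0$. This settles part (i) of the Rate Problem.

\begin{corollary}\label{main}
There is a multiplicity one SL cycle $N$ in a ball about $0$ in $\C^3$, which is a smooth embedded submanifold away from $0$, with the following properties. Its tangent cone at $0$ is the pair of planes $\mathbf C_0$, with multiplicity one. As $r\to0$,
\begin{align*}
d(r)&=\exp\bigl(-(1+o(1))\sqrt{\log(1/r)}\,\bigr),\\
\Theta(r)-2&=\exp\bigl(-(4+o(1))\sqrt{\log(1/r)}\,\bigr).
\end{align*}
In particular, $N$ does not converge to its tangent cone at a power rate.
\end{corollary}

The product $N\times\R^{m-3}\subset\C^m$ has the same function $d(r)$. So the power rate fails in every dimension $m\ge3$, for two planes meeting in codimension two. The slow rate can also be made visible in the singular set.

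\begin{corollary}\label{singset}
There is an SL cycle $T$ in a ball about $0$ in $\C^3$ such that, for every $\beta>0$ and every neighbourhood $U$ of $0$, the set $U\cap\operatorname{Sing}T$ is not contained in any finite union of compact embedded $C^{1,\beta}$ arcs.
\end{corollary}

\begin{proof}
Let $N$ be the example above. As $v$ is even in $x$, \eqref{cr} gives $u_y(0,y)=0$ for $y\neq0$, and so $u(0,y)=0$. Hence $N$ contains the curve
\[
\Gamma=\bigl\{(\zeta,\zeta,0):\zeta^2=v(0,y)+iy,\ \ 0<y<y_0,\ \ \Re\zeta>0\bigr\}
\]
for small $y_0$. Define $g\in\mathrm{SU}(3)$ to fix $(1,1,0)$, multiply $(1,-1,0)$ by $-i$, and multiply $(0,0,1)$ by $i$. Then $T=N+g(N)$ is an SL cycle, and $\Gamma$ lies in both summands.

Along $\Gamma$, the tangent planes of $N$ and $g(N)$ converge to $\Pi_+$ and $g(\Pi_+)$ as $y\to0$. These are distinct, since $(0,0,i)$ lies in the second but not the first. So $\Gamma\subset\operatorname{Sing}T$ if $y_0$ is small.

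By \eqref{traces}, on $\Gamma$ we have $\arg\zeta-\pi/4=\sigma(|\zeta|)^{2+o(1)}$. Thus for any fixed line through $0$, points $z\in\Gamma$ near $0$ have distance at least $|z|\,\sigma(|z|)^{2+o(1)}$ from it. But near $0$, a $C^{1,\beta}$ arc through $0$ stays within $O(|z|^{1+\beta})$ of its tangent line. So every compact embedded $C^{1,\beta}$ arc misses all points of $\Gamma$ sufficiently close to $0$.
\end{proof}

\subsection{Conclusions}

Corollary \ref{main} shows that the theorem of Allard and Almgren does not extend to links with transverse double points, even when the link is a pair of great spheres. It also shows that the exceptional set in the power decay estimates of \cite{KrWi,DMS} can contain points whose tangent cone is a pair of multiplicity one planes.

There are consequences for methods too. Write $m(r)=\Theta(r)-2$. Li \cite{Li} proves an inequality
\[
m(4r)-m(r/4)\ge C^{-1}m(r)^q\qquad\text{for some }q\in(1,2).
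\]
With $q=1$ this would force $m$ to decay like a power of $r$, so our example shows that $q=1$ is impossible. For the same reason, no epiperimetric inequality with a fixed gain, like White's \cite{Whit} in dimension two, can hold at $\mathbf C_0$.

Theorem \ref{ribbon} shows that the slow rate is not an accident of special boundary data. It occurs along an edge of the singular fibres for an open set of Joyce's fibrations.

Finally, the upper bounds in Theorem \ref{geom} rely on the circle symmetry and on the graphical form \eqref{graph}. We expect that neither is needed for a bound of the same type, but we have not proved this.

\begin{conjecture}
Let $N$ be an SL cycle near $0$ in $\C^3$ whose tangent cone at $0$ is a pair of multiplicity one planes meeting along a line. Then $d(r)=O(\sigma(r)^c)$ for some $c>0$.
\end{conjecture}

\end{document}
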